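\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\newcommand{\pee}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\caH}{\mathcal H}
\newcommand{\caG}{\mathcal G}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\gcb}[1]{\mathrm{GCB}(#1)}
\newcommand{\lsi}[1]{\mathrm{LSI}(#1)}
\newcommand{\poi}[1]{\mathrm{PI}(#1)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Log-Sobolev inequalities for irreversible\\ lattice spin-flip dynamics}
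\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study translation-invariant, finite-range spin-flip dynamics with positive rates on $\Zd$. We assume neither reversibility, nor monotonicity, nor weak interaction, and the steady state need not be a Gibbs measure. We prove that the steady state satisfies a log-Sobolev inequality if and only if its local perturbations die out exponentially fast in total variation. This is also equivalent to contraction of the Hamming--Wasserstein distance at one single time, and to a log-Sobolev inequality for the law of the process that is uniform in time and in the initial configuration. Next we show that these properties survive all small changes of the rates, and that they keep the constant in the Gaussian concentration bound bounded for all times. Finally, we prove that exponential ergodicity alone gives time-uniform Gaussian concentration for the Hamming distance.
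\end{abstract}

\tableofcontents

\section{Introduction}

A measure on spin configurations has Gaussian concentration if its observables obey the same fluctuation bounds as for independent spins. The log-Sobolev inequality is a stronger property, which also governs the speed of relaxation. In equilibrium there is a well-developed theory of both. Gibbs measures in the Dobrushin regime have Gaussian concentration \cite{kuelske}. Stroock and Zegarlinski proved that a log-Sobolev inequality uniform in the volume and the boundary condition is equivalent to Dobrushin--Shlosman mixing, and to uniformly fast relaxation of the Glauber dynamics \cite{sz92}. They also showed that the inequality for one infinite-volume Gibbs measure forces exponential ergodicity \cite{sz95}. This theory rests on the explicit conditional probabilities of the measure.

Without detailed balance, for instance for spins coupled to two heat baths, the steady state is known only through the dynamics. Chazottes, Collet and Redig \cite{ccr} proposed to reach it by following concentration along the evolution, since an inequality whose constant stays bounded in time passes to the limit. They carried this out for rates close to those of independent flips, where the expansion of \cite{mn} shows that the relevant measures are high-temperature Gibbs measures. For general rates they obtained a variance bound whose constant grows with time. Their work leads to the following questions.
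\begin{enumerate}
\item For which dynamics does the law of the process satisfy concentration inequalities with constants bounded in time?
\item When does a non-equilibrium steady state satisfy a log-Sobolev inequality?
\item Are these properties stable under small changes of the rates?
\end{enumerate}

We treat all translation-invariant, finite-range dynamics with positive rates, in every dimension. Our main result, Theorem \ref{main}, is a counterpart of the Stroock--Zegarlinski equivalences out of equilibrium. The steady state satisfies a log-Sobolev inequality exactly when the dynamics brings local perturbations back to it exponentially fast, and exactly when all the transient laws satisfy this inequality with a common constant. Several apparently much weaker properties turn out to be equivalent to these, and the set of rates for which they hold is open. On this whole set the Gaussian concentration bound is conserved with bounded constants.

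One of the equivalent properties is contraction of the Wasserstein distance at a single time. That such a contraction should imply decay of entropy is known as the Peres--Tetali conjecture. It fails for general Markov chains \cite{munch}. It holds if the time-reversed chain has a coupling which never increases the distance \cite{cms}, and it holds for Gibbs measures if there is contraction under all pinnings \cite{bccpsv,liu}. Neither hypothesis is available in our setting. For diffusions, log-Sobolev inequalities for non-equilibrium steady states are obtained in \cite{mw}. Concerning the third question, Crawford and De Roeck \cite{cdr} proved that exponential ergodicity of an attractive dynamics survives small perturbations; see \cite{stable} for a recent discussion of the stability of fast mixing.

The proof has two parts. The first shows that the effect of a spin flip can be undone by changing the noise in a bounded region only. For a typical configuration this follows from an entropy count: the boundary of a box is too small to keep a record of the flips in its bulk. The second part derives the log-Sobolev inequality. We tilt the process by a function of its final state, as in \cite{lehec}, and trace the relative entropy backwards in time along a random set of sites whose density is halved at each step. It follows that a fixed fraction of the entropy is produced in a bounded time before the end. The backward sets are in the spirit of information percolation \cite{ls}, and each step adapts the comparison with erasure channels of Polyanskiy and Wu \cite{pw}. All we use about the conditional probabilities of the measures is that they are bounded below.

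We do not prove that exponential ergodicity of local observables alone implies the conditions of Theorem \ref{main} for a general dynamics. Under this weaker hypothesis we prove time-uniform Gaussian concentration for the unweighted Hamming distance (Theorem \ref{hamming}). Earlier results of this kind start from a contracting coupling or from a finitary coding, see \cite{dgw,cgt}.

Section \ref{sec:setting} fixes the notation, and Section \ref{sec:main} contains the main theorem and its consequences. Section \ref{sec:finite} deals with bounded times. The two parts of the proof occupy Sections \ref{sec:local} and \ref{sec:lsi}, and are assembled in Section \ref{sec:cycle}. Section \ref{sec:hamming} treats general exponentially ergodic dynamics.

\section{Setting: functional inequalities, entropy, spin-flip dynamics}\label{sec:setting}

Let $\Omega=\{-1,1\}^{\Zd}$ with $d\ge1$. We use the supremum norm on $\Zd$, and $B_r$ is the ball of radius $r$ around the origin. The configuration $\si^i$ is $\si$ with the spin at $i$ reversed. For $f:\Omega\to\mathbb R$ we put
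\[
\theta_if(\si)=f(\si^i),\qquad \nabla_if=\theta_if-f,\qquad \delta_if=\sup\nabla_if,\qquad \Gamma f=\sum_i(\nabla_if)^2 ,
\]
and $\|\delta f\|_p$ is the $\ell^p$ norm of $(\delta_if)_i$. We write $\|\mu-\nu\|\in[0,1]$ for the total variation distance, and $\|\mu-\nu\|_\La$ for that of the marginals on $\La$.

\subsection{Functional inequalities}

Let $\Ent_\mu(g)=\mu(g\log g)-\mu(g)\log\mu(g)$.

\begin{definition}
A probability measure $\mu$ satisfies the log-Sobolev inequality $\lsi C$, the Poincar\'e inequality $\poi C$, or the Gaussian concentration bound $\gcb C$, if for all local $f$ we have, respectively,
\[
\Ent_\mu(f^2)\le C\mu(\Gamma f),\qquad \Var_\mu(f)\le C\mu(\Gamma f),\qquad \log\mu\big(e^{f-\mu(f)}\big)\le C\|\delta f\|_2^2 .
\]
\end{definition}

By freezing the spins outside large boxes, these inequalities extend to continuous $f$ with $\|\delta f\|_2<\infty$. They pass to weak limits, and $\lsi C$ implies $\poi{C/2}$ by linearization.

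\begin{lemma}\label{herbst}
$\lsi C$ implies $\gcb{C+2}$.
\end{lemma}

\begin{proof}
If $\|\delta f\|_\infty\le1$ and $0<x\le1$, then $\Gamma(e^{xf/2})\le x^2\|\delta f\|_2^2\,e^{xf}$. Hence $x^{-1}\log\mu(e^{xf})$ has derivative at most $C\|\delta f\|_2^2$, which gives the bound with constant $C$ (Herbst's argument). For general $f$, freeze the spins with $\delta_if>1$. This changes $f$ by at most $\|\delta f\|_2^2$.
\end{proof}

\subsection{Entropy}

We write $H(\nu|\mu)$ for the relative entropy and $\mathsf h(\nu)$ for the Shannon entropy. We use freely the chain rule, convexity, data processing and Pinsker's inequality, together with three further facts.

First, the function $\phi(y,x)=y\log(y/x)-y+x$ satisfies
\begin{equation}\label{phi}
(\sqrt y-\sqrt x)^2\le\phi(y,x)\le\big(2+\log^+(y/x)\big)(\sqrt y-\sqrt x)^2 .
\end{equation}
The lower bound is $\log z\ge1-1/z$ at $z=\sqrt{y/x}$. The upper bound follows by integrating from $1$ to $y/x$, since $\log z/(1-z^{-1/2})\le2+\log^+z$.

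Second, every Markov kernel $K$ satisfies \cite{dlm}
\begin{equation}\label{sdpi}
H(\nu K|\mu K)\le\sup_{x,x'}\|K(x,\cdot)-K(x',\cdot)\|\;H(\nu|\mu).
\end{equation}

Third, if two laws $\nu,\nu'$ on $\{-1,1\}^n$ can be coupled with at most $\eps n$ disagreements on average, Fano's inequality gives
\begin{equation}\label{fano}
|\mathsf h(\nu)-\mathsf h(\nu')|\le2n\sqrt\eps .
\end{equation}

\subsection{Dynamics and graphical construction}

Throughout, the flip rates $c(i,\si)$ are translation invariant, depend only on the spins within distance $R\ge1$ of $i$, and satisfy $0<a<c(i,\si)<b$. The generator is $L=\sum_ic(i,\cdot)\nabla_i$, the semigroup is $S(t)$, and $\nu S(t)$ is the law at time $t$ when the initial law is $\nu$. Continuous functions with $\|\delta f\|_1<\infty$ belong to the domain of $L$, and $S(t)$ preserves this class \cite[Chapter I]{ligg}. The same rates define a dynamics on each large torus, whose semigroup converges to $S(t)$ on local functions. The constants $C<\infty$ and $\gamma\in(0,1]$ depend only on the dynamics and may change from line to line.

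\begin{definition}
The dynamics is exponentially ergodic if there is a probability measure $\mu$ such that, for all $\si$, all $t$ and all finite $\La$,
\begin{equation}\label{erg}
\|\delta_\si S(t)-\mu\|_\La\le C|\La|e^{-\gamma t}.
\end{equation}
\end{definition}

In that case $\mu$ is the only stationary measure, and it is translation invariant.

Let $\lambda=2\kappa b$, where $\kappa=\kappa(d,R,a,b)\ge1$ is the constant in \eqref{harnack} below. Each site carries a Poisson clock of rate $\lambda$, and each ring carries an independent label $U$, uniform on $[0,1]$. Rings and labels together form the \emph{noise}. At a ring at $i$ the spin becomes $+1$ if $U\le p(i,\si)$ and $-1$ otherwise. Here $p(i,\si)=c(i,\si)/\lambda$ if $\si_i=-1$, and $p(i,\si)=1-c(i,\si)/\lambda$ if $\si_i=1$. This constructs the process $X^\si_t$ for all initial configurations $\si$ at once.

A \emph{chain} is a sequence of rings with increasing times whose successive sites are within distance $R$. It is \emph{$k$-long} if it has at least $k/(2R)$ rings. The \emph{past} of a site $j$ in a time interval is the set of rings that lie on a chain ending at $j$. The final spin at $j$ is determined by the noise in its past and by the initial spins at $j$ and within distance $R$ of its past.

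The expected number of chains of $m$ rings which come within distance $R$ of a given site during a time $t$ is at most $m(\lambda|B_R|t)^m/m!$. So we can fix $v\ge8R$ such that, for $k\ge v\max(t,1)$,
\begin{equation}\label{speed}
\pee\big(\text{a $k$-long chain comes within distance $R$ of the origin during }[0,t]\big)\le e^{-k}.
\end{equation}

Given $r\ge v$ and a box $Q$, let $Q_m$ be the set of sites at distance more than $mr$ from $Q^c$, for $m=1,2,3$. We call $Q$ \emph{sealed} during a time interval if $Q\setminus Q_2$ contains no $r$-long chain. In a sealed box no chain crosses $Q\setminus Q_1$ or $Q_1\setminus Q_2$, and therefore:
\begin{itemize}
\item[(S1)] the evolution in $Q_1$ is determined by the initial spins and the noise in $Q$;
\item[(S2)] the past of a site outside $Q_1$ stays at distance more than $R$ from $Q_2$.
\end{itemize}

\begin{lemma}\label{split}
Let $f$ be continuous and depend only on the spins in $A\subset\Zd$. Let $k\ge v\max(t,1)$ and $\eps\ge\|\delta_{\si^i}S(t)-\delta_\si S(t)\|_A$. Then
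\begin{equation}\label{q}
|\nabla_iS(t)f(\si)|\le\sum_jq(j-i)\,\delta_jf,\qquad
q(j)=\begin{cases}2\eps,&|j|\le k,\\ e^{-|j|},&|j|>k.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $f_0$ be $f$ with the spins in $i+B_k$ frozen to $+1$. Then $|f-f_0|\le\sum_{|j-i|\le k}\delta_jf$, and we bound the contribution of $f-f_0$ by total variation. For $f_0$ we run both processes with the same noise. By \eqref{speed} they differ at a site $j\notin i+B_k$ with probability at most $e^{-|j-i|}$.
\end{proof}

\section{Time evolution of the log-Sobolev inequality}\label{sec:main}

This section states the main result and applies it to the conservation of concentration.

\subsection{A general equivalence}

\begin{theorem}\label{main}
For a translation-invariant, finite-range spin-flip dynamics with positive rates on $\Zd$, the following are equivalent.
\begin{enumerate}
\item[(a)] There is a stationary measure $\mu$ such that $\|\nu S(t)-\mu\|\le C|\La|e^{-\gamma t}$ whenever $\La$ is finite and $\nu$ has the same marginal as $\mu$ outside $\La$.
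\item[(b)] $\sup_\si\|\delta_{\si^0}S(t)-\delta_\si S(t)\|=o(t^{-d})$ as $t\to\infty$.
\item[(c)] There are $t>0$ and $\rho<1$ such that $\|\delta S(t)f\|_\infty\le\rho\|\delta f\|_\infty$ for all continuous $f$.
\item[(d)] For all $\si$, the measure $\delta_\si S(t)$ satisfies $\poi{C_t}$, where $C_t=o(t)$ does not depend on $\si$.
\item[(e)] There is $C$ such that $\delta_\si S(t)$ satisfies $\lsi C$ for all $\si$ and all $t$.
\item[(f)] Some stationary measure satisfies a log-Sobolev inequality.
\item[(g)] There is a stationary measure $\mu$ such that $H(\nu S(t)|\mu)\le Ce^{-\gamma t}H(\nu|\mu)$ for all $\nu$ and $t$.
\end{enumerate}
Moreover, for each $R$, the set of positive rates of range $R$ with these properties is open.
\end{theorem}

By Kantorovich duality, (c) is contraction of the Wasserstein distance built on the Hamming distance. The coupling that achieves it is not required to be Markovian or local. The proof of the theorem is completed in Section \ref{sec:cycle}.

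\begin{corollary}\label{conserve}
Assume the conditions of Theorem \ref{main}.
\begin{enumerate}
\item If $\nu$ satisfies $\gcb{C_\nu}$, then $\nu S(t)$ satisfies $\gcb{C+CC_\nu e^{-\gamma t}}$ for all $t$.
\item If $\nu$ satisfies $\lsi{C_\nu}$, then $\nu S(t)$ satisfies $\lsi{C+CC_\nu}$ for all $t$.
\item The stationary measure is unique and satisfies both inequalities.
\end{enumerate}
\end{corollary}

\begin{proof}
By (e) and Lemma \ref{herbst}, all $\delta_\si S(t)$ satisfy $\gcb C$. Conditioning on the initial configuration, as in \cite[Theorem 3.1]{ccr}, bounds the centered log-Laplace transform of $f$ under $\nu S(t)$ by $C\|\delta f\|_2^2+C_\nu\|\delta S(t)f\|_2^2$. By (b), for some $t$ the kernel in \eqref{q} has sum less than one. Young's inequality and the semigroup property give $\|\delta S(t)f\|_2\le Ce^{-\gamma t}\|\delta f\|_2$, which proves the first statement.

For the second, Lemma \ref{finite} below, Jensen's inequality and (e) give, for $t\ge1$,
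\[
\Gamma\sqrt{S(t)g}\,(\si)\le C\Ent_{\delta_\si S(1)}\big(S(t-1)g\big)\le C\Ent_{\delta_\si S(t)}(g)\le C\,S(t)\Gamma\sqrt g\,(\si).
\]
The same lemma gives the resulting bound for $t\le1$. Now use
$\Ent_{\nu S(t)}(g)=\int\Ent_{\delta_\si S(t)}(g)\dd\nu(\si)+\Ent_\nu(S(t)g)$.
The third statement follows by letting $t\to\infty$, because (a) implies \eqref{erg} by Lemma \ref{atoerg}.
\end{proof}

\subsection{Non-equilibrium steady states}

A dynamics is attractive if $c(i,\si)$ increases with $\si$ on $\{\si_i=-1\}$ and decreases with $\si$ on $\{\si_i=1\}$.

\begin{corollary}
The conditions of Theorem \ref{main} hold in the following cases.
\begin{enumerate}
\item The dynamics is in the $M<\eps$ regime of \cite[Chapter I]{ligg}.
\item The dynamics is attractive and exponentially ergodic.
\item The rates are $c_{\beta,h}+\eps c'$. Here $c_{\beta,h}$ are the heat-bath rates of the nearest-neighbor Ising ferromagnet with $\beta<\beta_c$ or $h\ne0$, the function $c'$ is any translation-invariant function of finite range, and $|\eps|$ is small enough.
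\end{enumerate}
\end{corollary}

\begin{proof}
In the first case, \cite[Theorem I.3.9]{ligg} bounds $\delta S(t)f$ by the convolution of $\delta f$ with a kernel of sum $e^{(M-\eps)t}$, which gives (c).

In the second case the graphical construction is monotone. By \eqref{erg}, the processes started from all plus and from all minus differ at a given site with probability at most $Ce^{-\gamma t}$. Together with \eqref{speed} this gives $\pee(X_t^\si\ne X_t^{\si^0})\le Ct^de^{-\gamma t}$ for $t\ge1$, hence (b).

In the third case, the Ising model has exponential weak mixing \cite{ott}. For attractive Glauber dynamics this implies exponential ergodicity \cite{mo}. So the second case applies at $\eps=0$, and we conclude by openness.
\end{proof}

For instance, an Ising model anywhere off its transition line can be weakly coupled to a second heat bath at an arbitrary temperature, or to an arbitrary local drive. The resulting steady state satisfies a log-Sobolev inequality and has Gaussian concentration.

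\section{Bounded times}\label{sec:finite}

The estimates of this section need no ergodicity. We prove them on tori, with constants that depend only on $d,R,a,b$. We begin with a Harnack inequality.

\begin{lemma}\label{forced}
There are $s_0\in(0,1]$ and $C_0\ge1$ such that, for $g\ge0$, sites $i_1,\dots,i_k$, and times $t_0,\dots,t_k\ge0$ with sum $s\in(0,s_0]$,
\[
S(t_0)\,\theta_{i_1}S(t_1)\cdots\theta_{i_k}S(t_k)\,g\le(C_0/s)^k\,S(s)g .
\]
\end{lemma}

\begin{proof}
The left side describes the process with $k$ additional forced flips. Fix the initial and the final configuration. The transition probability is $\int\prod_jW_j\dd x$, where $x_j\subset(0,s)$ is the finite set of times of the unforced flips at $j$, the parity of $n_j=|x_j|$ is prescribed, and
\[
W_j=\exp\Big(-\int_0^sc(j,\si(\tau))\dd\tau\Big)\prod_{\tau\in x_j}c(j,\si(\tau-)).
\]
The sets $x_j$ with $n$ points have Lebesgue measure $s^n/n!$. With $K=\max(e^b,1/a)$ we have $K^{-1-n_j}\le W_j\le K^{n_j}$.

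Let $F=\{i_1,\dots,i_k\}$. Let $A\supset F$ be the set of sites that can be reached from $F$ by steps of length at most $R$ onto sites with $n_j\ge2$. Let $A^+$ be its $R$-neighborhood, so that $n_j\le1$ on $A^+\setminus A$. Fix $A$ and $(x_j)_{j\notin A}$. The product $W=\prod_{j\notin A^+}W_j$ depends neither on $(x_j)_{j\in A}$ nor on the forced flips. The integral over $(x_j)_{j\in A}$ is at most
\[
W\,K^{|A^+|}e^{K|A|}s^{2|A\setminus F|}.
\]
Without forced flips, the same $(x_j)_{j\notin A}$ and the choice $n_j\le1$ on $A$ contribute at least $WK^{-2|A^+|}s^{|A|}$. The ratio is at most $C^{|A|}s^{|A|-2|F|}$. There are at most $2^{m|B_R|}$ possible sets $A$ of size $m$. For small $s$, the sum over $A$ is therefore at most $(C_0/s)^{|F|}$.
\end{proof}

In particular, with $\kappa=C_0/s_0$,
\begin{equation}\label{harnack}
\theta_iS(t)g\le\kappa\,S(t)g,\qquad S(t)\theta_ig\le\kappa\,S(t)g\qquad(t\ge s_0,\ g\ge0).
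\end{equation}
This passes to $\Zd$. The second bound is a \emph{finite energy} property. Under $\nu S(t)$ with $t\ge s_0$, and so under any stationary measure, each configuration on a finite set $\La$ has conditional probability at least $(1+\kappa)^{-|\La|}$ given the other spins.

\begin{lemma}\label{finite}
For every $T$ there is $C_T$ such that, for $t\le T$ and $g>0$,
\[
\Gamma\sqrt{S(t)g}\le C_T\,S(t)\Gamma\sqrt g,\qquad \Ent_{\delta_\si S(t)}(g)\le C_T\,S(t)\Gamma\sqrt g\,(\si).
\]
Moreover $\Gamma\sqrt{S(1)g}\,(\si)\le C\Ent_{\delta_\si S(1)}(g)$.
\end{lemma}

\begin{proof}
Let $s\le s_0$ and $u=S(s)g$. We have
\[
\nabla_iL=L\nabla_i+\sum_{|j-i|\le R}\big(\nabla_ic(j,\cdot)\big)\,\theta_i\nabla_j .
\]
Iterate Duhamel's formula. The term of order $k$ contains $k$ forced flips and is integrated over a simplex of volume $s^k/k!$. Lemma \ref{forced} thus gives
\[
|\nabla_iu|\le\sum_jM_{ij}\,S(s)|\nabla_jg|,\qquad M=e^{bC_0N},\quad N_{ij}=\mathbf 1_{|i-j|\le R}.
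\]
The matrix $M$ is symmetric, with row sums $m=e^{bC_0|B_R|}$. Put $x_i^2=\sum_jM_{ij}S(s)(\nabla_j\sqrt g)^2$. Since $|\nabla_jg|\le2\sqrt g\,|\nabla_j\sqrt g|+(\nabla_j\sqrt g)^2$, the Cauchy--Schwarz inequality gives $|\nabla_iu|\le2\sqrt{mu}\,x_i+x_i^2$. On the other hand,
\[
|\nabla_iu|\ge|\nabla_i\sqrt u|\,\max\big(\sqrt u,|\nabla_i\sqrt u|\big).
\]
Hence $|\nabla_i\sqrt u|\le3\sqrt m\,x_i$. Summing the squares over $i$, and iterating in time, proves the first inequality.

Next we use the semigroup interpolation
\begin{equation}\label{interp}
\Ent_{\delta_\si S(t)}(g)=\int_0^tS(t-s)\,\mathcal I\big(S(s)g\big)(\si)\dd s,\qquad \mathcal I(u)=\sum_ic(i,\cdot)\,\phi(\theta_iu,u).
\end{equation}
By \eqref{phi}, Lemma \ref{forced} and \eqref{harnack}, the function $u=S(s)g$ satisfies
\[
a\,\Gamma\sqrt u\le\mathcal I(u)\le C\big(1+\log^+(1/s)\big)\,\Gamma\sqrt u .
\]
Insert these bounds in \eqref{interp}. The first inequality, applied at time $s$ and at time $1-s$ respectively, gives the two remaining statements.
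\end{proof}

By approximation and Fatou's lemma, Lemma \ref{finite} also holds on $\Zd$ for local $g>0$. Its last statement holds for all continuous $g\ge0$.

\section{Undoing a spin flip locally}\label{sec:local}

We now introduce a condition that involves one finite box and one finite time, and we derive it from property (a).

\subsection{A finite-volume condition}

Fix a finite set $\La$ and a time $t$. Initial spins $\xi$ and noise $\omega$ in $\La$, together with prescribed trajectories for the spins outside $\La$, determine an evolution in $\La$. We call $(\xi,\omega)$ and $(\xi',\omega')$ \emph{equivalent in $\La$} if, for every choice of the outside trajectories, the two evolutions
\begin{itemize}
\item agree on all of $\La$ at time $t$, and
\item agree at all times on the sites within distance $R$ of $\La^c$.
\end{itemize}
Let $D_t^\La(\xi,\xi')$ be the infimum, over all couplings of two copies $\omega,\omega'$ of the noise, of the probability that they are not equivalent. By gluing couplings, $D^\La_t$ is a pseudometric. It depends only on the spins in $\La$.

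Equivalent pairs can be exchanged inside any larger system. Indeed, suppose the initial spins and the noise are the same outside $\La$. By induction over the rings, the two evolutions then agree outside $\La$ at all times, and so they agree everywhere at time $t$. Consequently, if $\xi=\xi'$ outside $\La$, then $D_t^\La(\xi,\xi')$ does not increase when $t$ or $\La$ is enlarged. It also bounds the total variation distance between the laws of $X^\xi_t$ and $X_t^{\xi'}$, conditionally on any realization of the noise outside $\La$.

\begin{definition}[Condition L]
There are $t_0\ge1$, $k\ge vt_0$ and a finite set $\La\ni0$ such that the kernel $q$ of \eqref{q}, with $\eps=\max_\xi D^\La_{t_0}(\xi,\xi^0)$, has sum less than one.
\end{definition}

\begin{lemma}\label{open}
Condition L is an open condition on the rates.
\end{lemma}

\begin{proof}
Keep $a,b,R$, and hence $\lambda$ and $v$, fixed. If the rates change by at most $\eta$, each of the finitely many thresholds $p(i,\si)$ moves by at most $\eta/\lambda$. With probability $1-O(\eta)$, no label in $\La\times[0,t_0]$ falls between an old threshold and the new one, and then every ring acts in the same way for both dynamics. So $D_{t_0}^\La$ changes by $O(\eta)$.
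\end{proof}

\begin{lemma}\label{iterate}
Assume Condition L. Let $r\ge t\ge1$ with $r$ an integer, and consider a torus of side larger than $4r$. For every $\xi$ and every realization of the noise outside $B_r$, the conditional laws of $X_t^\xi$ and $X_t^{\xi^0}$ are within total variation distance $Ce^{-\gamma t}$.
\end{lemma}

\begin{proof}
Choose $r_0>k$ with $\La\subset B_{r_0}$. For $i\in B_r$, let $m_n(i)$ be the supremum of the conditional distance between $X_s^\xi$ and $X_s^{\xi^i}$, taken over $\xi$, the outside noise, and $s\ge nt_0$. Set $m_n=1$ on $\Zd\setminus B_r$. We claim that
\begin{equation}\label{rec}
m_n(i)\le\sum_{j\in\Zd}q(j-i)\,m_{n-1}(j)\qquad\text{for }|i|\le r-r_0 .
\end{equation}
Take an event at time $s$, and let $f$ be its conditional probability as a function of the configuration at time $t_0$. Then $0\le f\le1$, and $\delta_jf\le m_{n-1}(j)$ for $j\in B_r$. Repeat the proof of Lemma \ref{split}. The term $f-f_0$ is controlled by $D_{t_0}^{i+\La}$. For $f_0$, let $j^*$ be a site outside $B_r$ closest to $i$. With probability at most $e^{-|j^*-i|}=q(j^*-i)m_{n-1}(j^*)$, a chain inside $B_r$ that starts within distance $R$ of $i$ comes within distance $R$ of $B_r^c$. Otherwise all disagreements are produced by chains inside $B_r$, to which \eqref{speed} applies. This proves \eqref{rec}.

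Choose $\alpha>0$ with $\bar q=\sum_jq(j)e^{\alpha|j|}<1$. By induction, $m_n(i)\le\bar q^{\,n}+e^{\alpha(|i|-r+r_0)}$ for all $i$. Now take $i=0$ and $n=\lfloor t/t_0\rfloor$.
\end{proof}

\subsection{Return to the steady state implies Condition L}

\begin{lemma}\label{atoerg}
Property (a) implies exponential ergodicity.
\end{lemma}

\begin{proof}
For $t\ge1$, let $\nu$ be obtained from $\mu$ by replacing the spins in $\La+B_{vt}$ by those of $\si$. By \eqref{speed}, $\|\delta_\si S(t)-\nu S(t)\|_\La\le|\La|e^{-vt}$. Apply (a) to $\nu$.
\end{proof}

In the rest of this section $s$ is large, and
\[
r=\lceil2vs\rceil,\qquad\ell=\lceil e^{\sqrt s}\,\rceil,\qquad w=(\log s)^2 .
\]
A quantity is \emph{negligible} if it is $O(s^{-m})$ for every $m$. We first undo a flip in a typical configuration.

\begin{lemma}\label{typical}
If the dynamics is exponentially ergodic, then for large $s$,
\[
\int D_{s+1}^{B_{2\ell}}(\si,\si^0)\dd\mu(\si)\le\ell^{-1/3}.
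\]
\end{lemma}

\begin{proof}
Let $Q=B_\ell$, and let $\mathcal N$ be the noise outside $Q_2$. For $\tau\in[0,1]$, start the process at time $\tau$ from $\xi$. Let $m_\tau(\xi)$ be the conditional law, given $\mathcal N$, of its spins in $Q_1$ at time $s+1$.

Let $X$ be the stationary process. Given $X_0$ and $\mathcal N$, the process $M_\tau=m_\tau(X_\tau)$ is a martingale with values in a finite-dimensional simplex, driven by the Poisson noise in $Q_2$. It\^o's formula gives
\begin{equation}\label{ito}
\E\big[\mathsf h(M_0)-\mathsf h(M_1)\big]=\E\int_0^1\sum_{i\in Q_2}c(i,X_\tau)\,H\big(m_\tau(X_\tau^i)\,\big|\,m_\tau(X_\tau)\big)\dd\tau ,
\end{equation}
where $X_\tau^i$ is $X_\tau$ flipped at $i$.

If $Q_2$ contains no $r$-long chain, the final spins in $Q_3$ do not depend on $\mathcal N$. By \eqref{erg} and \eqref{speed}, the marginals of $M_0$ and $M_1$ on $Q_3$ are therefore both within $C\ell^de^{-\gamma s}$ of that of $\mu$. By \eqref{fano} their entropies differ by at most $1$. So the left side of \eqref{ito} is at most $|Q\setminus Q_3|+1\le Cr\ell^{d-1}$.

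The sum on the right side has at least $\ell^d$ terms. By Pinsker's inequality there are $\tau\in[0,1]$ and $i\in Q_2$ with
\[
\int\E\|m_\tau(\xi^i)-m_\tau(\xi)\|\dd\mu(\xi)\le C\sqrt{r/\ell}.
\]
Here we used that $X_\tau$ has law $\mu$ and is independent of the later noise.

Given $\xi$, use the same noise outside $Q_2$ for the processes started from $\xi$ and $\xi^i$. Conditionally on it, couple the noises in $Q_2$ so that the final spins in $Q_1$ agree with maximal probability. If they agree and $Q$ is sealed, then by (S1) and (S2) the two pairs are equivalent in $Q$. Hence
\[
\int D^Q_{s+1-\tau}(\xi,\xi^i)\dd\mu(\xi)\le C\sqrt{r/\ell}+|Q|e^{-r}\le\ell^{-1/3}.
\]
Since $Q\subset i+B_{2\ell}$, the lemma follows from the monotonicity of $D$ and translation invariance.
\end{proof}

Starting from an arbitrary configuration, the surroundings of a flip have become typical after time $s$. By then, however, the disagreement may fill $B_r$, and a change on $B_r$ is too costly to be handled by finite energy. We therefore split it into changes of diameter $O(w)$.

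\begin{proposition}\label{atoL}
Property (a) implies Condition L.
\end{proposition}

\begin{proof}
Write $D=D_{s+1}^{B_{3\ell}}$. Let $G(\si)$ be the maximum of $D(\si,\si')$ over all $\si'$ that differ from $\si$ only inside a ball of radius $vw$ centered in $B_r$. This is a local function with values in $[0,1]$. We pass from $\si$ to $\si'$ by single flips, and use Lemma \ref{typical} and \eqref{harnack}. This gives
\[
\mu(G)\le|B_r|\,|B_{vw}|\,(1+\kappa)^{|B_{vw}|}\,\ell^{-1/3},
\]
which is negligible. Next let
\[
\bar G(\si)=\max\{S(w)G(\eta):\ \eta=\si\text{ outside }B_r\}.
\]
Let $\nu$ be the law of a maximizer $\eta$ when $\si$ has law $\mu$. Then $\nu$ agrees with $\mu$ outside $B_r$, so by (a),
\[
\mu(\bar G)=\nu S(w)(G)\le\mu(G)+C|B_r|e^{-\gamma w}.
\]
This is negligible. By \eqref{speed}, $\bar G$ is uniformly within $|B_{3\ell}|e^{-\ell}$ of a function of the spins in $B_{4\ell}$. It follows from \eqref{erg} that $\sup_\si S(s)\bar G(\si)$ is negligible as well.

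Now fix any $\si$, and run the processes from $\si$ and $\si^0$ with the same noise. Except with probability $e^{-r}$, they agree outside $B_r$ at time $s$. In that case join $X_s^\si$ to $X_s^{\si^0}$ by at most $|B_r|$ single flips in $B_r$. Let all the intermediate configurations evolve for a further time $w$, with the same noise. Except with probability $e^{-vw}$, two consecutive ones then differ only within distance $vw$ of the flipped site. The triangle inequality gives
\begin{equation}\label{hybrid}
\E\,D\big(X^\si_{s+w},X^{\si^0}_{s+w}\big)\le e^{-r}+|B_r|\big(S(s)\bar G(\si)+e^{-vw}\big).
\end{equation}

Suppose that $B_{4\ell}$ contains no $\ell$-long chain during $[0,s+w]$. Then in this interval the trajectories outside $B_{4\ell}$ have no effect on $B_{3\ell}$, and the disagreement stays in $B_\ell$. From time $s+w$ on, use in $B_{3\ell}$ a nearly optimal coupling for $D$, and use the same noise elsewhere. With $t_0=2s+w+1$, this shows that $D_{t_0}^{B_{4\ell}}(\si,\si^0)$ is at most the right side of \eqref{hybrid} plus $|B_{4\ell}|e^{-\ell}$. This is negligible, uniformly in $\si$. So Condition L holds with $k=\lceil vt_0\rceil$ when $s$ is large.
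\end{proof}

\section{From Condition L to the log-Sobolev inequality}\label{sec:lsi}

We first prove a general entropy inequality, and then apply it to successive time layers. Given two probability measures $\pee$ and $\tilde\pee$, we write $H[Z]$ for the relative entropy of the law of $Z$ under $\tilde\pee$ with respect to its law under $\pee$. We write $H[Z\,|\,Z']$ for the conditional relative entropy.

\subsection{Comparison with random erasures}

Channels that are insensitive to their inputs transmit no more entropy than a sparse random sample of these inputs. When the channels are the same under both measures, this is the comparison used in \cite{pw}. We need to let them change.

\begin{lemma}\label{erasure}
Let $\zeta$ and $\xi=(\xi_1,\dots,\xi_m)$ take finitely many values, and let $Y=(Y_1,\dots,Y_m)$. Assume that under $\pee$:
\begin{enumerate}
\item $(\zeta,\xi)$ has full support, and each value of $\xi_k$ has conditional probability at least $e^{-N}$ given $\zeta$ and the other $\xi_l$;
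\item given $(\zeta,\xi)$ the $Y_k$ are independent, the law of $Y_k$ depends only on $(\zeta,\xi_k)$, and a change of $\xi_k$ moves this law by at most $\eps_k$ in total variation.
\end{enumerate}
Put $N'=4N+8$. Let $J$ be a random set containing each $k$ independently, with probability $p_k=\min(1,N'\eps_k)$. Then for every $\tilde\pee$,
\[
H[\zeta,Y]\le\E_J\,H[\zeta,\xi_J]+N'H[Y\,|\,\zeta,\xi].
\]
\end{lemma}

\begin{proof}
We first check that, if $y\le e^Nx$, then for all $z\ge0$,
\begin{equation}\label{triangle}
\phi(z,x)\le N'\big(\phi(z,y)+\phi(y,x)\big).
\end{equation}
For $z\le e^{2N+2}x$ this follows from \eqref{phi}. Otherwise $\log(z/y)\ge N+2$, and
\[
\phi(z,x)\le z\big(\log(z/y)+N\big)\le2z\big(\log(z/y)-1\big)\le2\phi(z,y).
\]

Fix $k$ and a set $I\subset\{k+1,\dots,m\}$, and let $O=(\zeta,Y_1,\dots,Y_{k-1},\xi_I)$. We claim that
\begin{equation}\label{oneblock}
H[Y_k\,|\,O]\le p_kH[\xi_k\,|\,O]+N'H[Y_k\,|\,O,\xi_k].
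\end{equation}
If $p_k=1$, this follows from the chain rule. Otherwise, condition on $O$. Let $\pi$ and $\tilde\pi$ be the laws of $\xi_k$ under $\pee$ and $\tilde\pee$, and let $K$ be the kernel from $\xi_k$ to $Y_k$ under $\pee$. Let $\alpha$ be the law of $Y_k$ under $\tilde\pee$. The assumptions give $\pi\ge e^{-N}$, and so $\tilde\pi K\le e^N\pi K$. By \eqref{triangle} and \eqref{sdpi},
\[
H(\alpha|\pi K)\le N'H(\alpha|\tilde\pi K)+N'\eps_kH(\tilde\pi|\pi).
\]
We bound the first term by convexity and average over $O$, which gives \eqref{oneblock}.

By convexity again, $H[Y_k\,|\,O,\xi_k]\le H[Y_k\,|\,\zeta,\xi,Y_1,\dots,Y_{k-1}]$. Therefore
\[
H[O,Y_k]\le(1-p_k)H[O]+p_kH[O,\xi_k]+N'H[Y_k\,|\,\zeta,\xi,Y_1,\dots,Y_{k-1}].
\]
Apply this successively for $k=m,\dots,1$, and sum the last terms by the chain rule.
\end{proof}

\subsection{Tracing the entropy backwards in time}

\begin{proposition}\label{Ltoe}
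Condition L implies property (e). The constant is also uniform over all sufficiently large tori.
\end{proposition}

\begin{proof}
It is enough to work on a large torus $V$. By Lemma \ref{finite} we may assume that the final time $T$ exceeds $2$. Fix $\si$ and $g>0$ with $S(T)g(\si)=1$. For $0\le s\le T$ put
\[
\nu_s=\delta_\si S(s),\qquad g_s=S(T-s)g,\qquad\caH(s)=\Ent_{\nu_s}(g_s).
\]
Then $\caH(0)=0$ and $\caH'(s)=\nu_s(\mathcal I(g_s))\ge0$. Lemma \ref{finite} gives
\begin{equation}\label{recent}
\caH(T)-\caH(s)=\int\Ent_{\delta_\xi S(T-s)}(g)\dd\nu_s(\xi)\le C_{T-s}\,\nu_T(\Gamma\sqrt g).
\end{equation}
We will show that $\caH(T)\le C(\caH(T)-\caH(s))$ for some $s$ with $T-s\le C$, which proves the proposition.

\medskip\noindent\emph{Step 1: the tilted process.}
Let $\pee$ be the law of the graphical construction started from $\si$, on the interval $[0,T-1]$. By \eqref{harnack}, the rates
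\[
\tilde c_s(i,\eta)=c(i,\eta)\,g_s(\eta^i)/g_s(\eta)
\]
are at most $\kappa b=\lambda/2$ on this interval. So we can realize them \emph{without changing the law of the rings}. Under $\tilde\pee$ the rings are the same Poisson process. The labels are drawn in chronological order, with a density which is constant on each side of the threshold and makes the flip probability equal to $\tilde c_s/\lambda$. The process $X$ is then the Doob transform, and $X_s$ has law $g_s\nu_s$. In particular $H[X_s]=\caH(s)$.

Let $d_e$ be the relative entropy of the conditional law of the label of the ring $e$ with respect to the uniform law. It depends only on the time and site of $e$ and on the configuration just before it. For $x,y\le1/2$ we have $\phi(1-y,1-x)\le\phi(y,x)$, so $d_e\le2\phi(\tilde c_s,c)/\lambda$. Hence
\begin{equation}\label{cost}
\tilde\E\sum_{e\text{ in }[s,s']}d_e\le2\big(\caH(s')-\caH(s)\big).
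\end{equation}

Let $t$ be a large constant, $r=\lceil vt\rceil$ and $\ell=r^{d+2}$. Put $T_k=T-1-kt$ for $0\le k\le m$, where $m$ is the last index with $T_m\ge1$, and put $T_{m+1}=0$. Layer $k$ is the interval $[T_{k+1},T_k]$. For $A\subset V$ and $i\in V$ define
\[
h_k(A)=H[X_{T_k}|_A],\qquad \Delta_k(i)=\tilde\E\sum_{e\text{ in the past of $i$ in layer }k}d_e .
\]
The number of sites whose past contains $e$ depends only on later rings. It is thus independent of $d_e$, and by \eqref{speed} its mean is at most $Ct^d$. From \eqref{cost} we get
\begin{equation}\label{sumdelta}
\sum_i\Delta_k(i)\le Ct^d\big(\caH(T_k)-\caH(T_{k+1})\big).
\end{equation}
Condition on $X_{T_{k+1}}$ and on all the rings of layer $k$. By the chain rule and convexity, the labels in the past of $A$ satisfy
\begin{equation}\label{labels}
H\big[\text{labels in the past of }A\ \big|\ X_{T_{k+1}},\text{ rings}\big]\le\sum_{i\in A}\Delta_k(i).
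\end{equation}
Since $X_0$ is deterministic, it follows that $h_m(A)\le\sum_{i\in A}\Delta_m(i)$.

\medskip\noindent\emph{Step 2: one layer.}
Let $k<m$ and $A\subset V$. We construct a random set $A'$ such that
\begin{equation}\label{layer}
h_k(A)\le\E\,h_{k+1}(A')+N'\sum_{i\in A}\Delta_k(i),\qquad \pee(j\in A')\le\sum_{i\in A}\psi(j-i),
\end{equation}
where $N'\le C\ell^d$, and where $\psi$ does not depend on $A$ and has sum at most $1/2$.

Write $\xi=X_{T_{k+1}}$ and $X=X_{T_k}$. Partition $V$ into boxes with sides between $\ell$ and $2\ell$, and translate the partition by an independent uniform vector. Let $\caG$ be generated by the partition and by the rings of the layer, without their labels, except those in the sets $Q_2$ of the sealed boxes $Q$. Whether a box is sealed is determined by $\caG$. Under $\pee$ and $\tilde\pee$ these data have the same law and are independent of $\xi$. We condition on $\caG$, which on average can only increase the relative entropy of $X|_A$.

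Let $A^\circ$ be the part of $A$ outside the sets $Q_1$ of the sealed boxes. By (S2), the past of $A^\circ$ is determined by $\caG$. Let $A^*$ consist of
\begin{itemize}
\item the sites of $A^\circ$ and the sites within distance $R$ of its past;
\item the sites within distance $r$ of $A$ that are not in the set $Q_3$ of a sealed box.
\end{itemize}
By (S2), $A^*$ does not meet $Q_3$ for any sealed $Q$. Put $\zeta=\xi|_{A^*}$ and $\xi_Q=\xi|_{Q\setminus A^*}$. Let $Y_Q$ consist of the labels of those rings in the past of $A^\circ$ that lie in $Q$ and, if $Q$ is sealed, of the spins $X|_{A\cap Q_1}$. Then $X|_A$ is a function of $(\zeta,Y)$.

We check the assumptions of Lemma \ref{erasure}. The first holds with $N=(2\ell)^d\log(1+\kappa)$ by finite energy, because $T_{k+1}\ge1$. Under $\pee$, the noises in different boxes are independent given $\caG$. By (S1), $Y_Q$ is a function of the noise and the initial spins in $Q$. If $Q$ is not sealed, or does not meet $A$, then $Y_Q$ does not depend on $\xi$, and $\eps_Q=0$.

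For the other boxes, a site $j\in Q\setminus A^*$ either lies in $Q_3$ or is at distance more than $r$ from $A$. In the first case $j+B_r\subset Q_2$, where the noise is neither conditioned on nor recorded among the labels in $Y_Q$. By Lemma \ref{iterate}, flipping $\xi_j$ moves the law of $Y_Q$ by at most $Ce^{-\gamma t}$. Sites of the second kind influence $Y_Q$ only through an $r$-long chain. So we can take
\[
\eps_Q=C|Q|e^{-\gamma t}+\pee(\text{an $r$-long chain meets }Q\,|\,\caG),\qquad\text{with}\quad\E\,\eps_Q\le C\ell^de^{-\gamma t}.
\]

Apply Lemma \ref{erasure}, and let $A'$ be the union of $A^*$ and the boxes in $J$. The variable $Y$ is a function of $\xi$, the partition, the rings, and the labels in the past of $A$. The rings have the same law under both measures, so \eqref{labels} bounds the average of $H[Y\,|\,\xi]$ over $\caG$. This gives the first inequality in \eqref{layer}.

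A given site fails to lie in the set $Q_3$ of a sealed box with probability at most $Cr/\ell+C\ell^de^{-r}$. A site of $A^*$ at distance more than $r$ from $A$ is joined to $A$ by a chain, to which \eqref{speed} applies. A box in $J$ meets $A$. So the second inequality in \eqref{layer} holds with
\[
\psi(x)=C\Big(\frac r\ell+\ell^de^{-r}\Big)\mathbf 1_{|x|\le r}+e^{-|x|}\,\mathbf 1_{|x|>r}+C\ell^{2d}e^{-\gamma t}\,\mathbf 1_{|x|\le2\ell}.
\]
As $\ell=r^{d+2}$, the sum of $\psi$ tends to $0$ when $t\to\infty$. We fix $t$ such that it is at most $1/2$.

\medskip\noindent\emph{Step 3: iteration.}
Start from $A_0=V$, and draw $A_{k+1}$ from $A_k$ as in Step 2. Then $\pee(j\in A_k)\le2^{-k}$ for every $j$. By \eqref{layer} and \eqref{sumdelta},
\[
\caH(T_0)=h_0(V)\le C_1\sum_{k=0}^m2^{-k}\big(\caH(T_k)-\caH(T_{k+1})\big),
\]
where $C_1$ does not depend on $V,\si,T,g$. Choose $k_0$ with $C_12^{-k_0}\le1/2$. The terms with $k\ge k_0$ contribute at most $\caH(T_0)/2$. With $s=T_{\min(k_0,m+1)}$ we obtain $\caH(T_0)\le2C_1(\caH(T_0)-\caH(s))$, and so
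\[
\caH(T)\le(2C_1+1)\big(\caH(T)-\caH(s)\big),\qquad T-s\le k_0t+2 .
\]
We conclude by \eqref{recent}.
\end{proof}

\section{Proof of the equivalence}\label{sec:cycle}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{atoL} and \ref{Ltoe}, (a) implies Condition L, which implies (e). Clearly (e) implies (d).

\emph{(d) implies (b).} Let $f$ be local with $0\le f\le1$, and let $W(s)=\Var_{\delta_\si S(s)}(S(t-s)f)$. Then
\[
W'(s)\ge a\,S(s)\Gamma\big(S(t-s)f\big)(\si)\ge aW(s)/C_s .
\]
Since $C_s=o(s)$ and $W(t)\le1$, we get $W(1)=O(t^{-m})$ for every $m$, uniformly in $f$ and $\si$. Apply \eqref{harnack} at time $1$ to the function $|S(t-1)f-S(t)f(\si)|$. This gives $|\nabla_0S(t)f(\si)|\le\kappa\sqrt{W(1)}$, and (b) follows.

\emph{(b) implies (c).} Use Lemma \ref{split} with $k=\lceil vt\rceil$ and $t$ large.

\emph{(c) implies (a).} By iteration, $\|\delta S(t)f\|_\infty\le Ce^{-\gamma t}$ for $0\le f\le1$. Let $\mu$ be any stationary measure, and couple $\nu$ and $\mu$ so that they agree outside $\La$.

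Thus (a)--(e) are equivalent to Condition L, and openness follows from Lemma \ref{open}. They imply (f), by Lemma \ref{atoerg} and passage to the limit.

\emph{(f) implies (g).} We follow Gross's argument \cite{gross}, which needs only stationarity. Let $\mu$ be stationary and satisfy $\lsi C$. Let $f>0$ be local, $u=S(t)f$ and $p=2e^{at/C}$. By convexity and stationarity,
\[
\mu(u^{p-1}Lu)\le\frac2p\,\mu\big(u^{p/2}Lu^{p/2}\big)\le-\frac ap\,\mu\big(\Gamma u^{p/2}\big).
\]
Therefore
\[
\frac{\mathrm d}{\mathrm dt}\log\|u\|_{L^p(\mu)}=\frac1{\mu(u^p)}\Big(\frac{a}{Cp}\Ent_\mu(u^p)+\mu(u^{p-1}Lu)\Big)\le0 .
\]
Take $f=e^{F/2}$ with $F$ local and $\mu(e^F)=1$. Jensen's inequality gives $\mu(e^{pS(t)F/2})\le\mu(u^p)\le1$, and hence $\frac p2\,\nu S(t)(F)\le H(\nu|\mu)$. The supremum over $F$ yields $H(\nu S(t)|\mu)\le e^{-at/C}H(\nu|\mu)$.

\emph{(g) implies (a).} If $\nu$ agrees with $\mu$ outside $\La$, finite energy gives $H(\nu|\mu)\le|\La|\log(1+\kappa)$. Pinsker's inequality finishes the proof.
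\end{proof}

\section{Gaussian concentration under exponential ergodicity}\label{sec:hamming}

Property (a) asks that a local perturbation be forgotten by all observables. Exponential ergodicity only asks that the initial condition be forgotten by local observables. In this last section we show that this is enough for Gaussian concentration with respect to the Hamming distance.

\begin{theorem}\label{hamming}
Assume that the dynamics is exponentially ergodic. There is $C$ such that, for all $\si$ and $t$, every finite set $A$, and every $f$ depending only on the spins in $A$,
\[
\log S(t)e^f(\si)-S(t)f(\si)\le C\,|A|\,\|\delta f\|_\infty^2 .
\]
The stationary measure satisfies the same bound.
\end{theorem}

\begin{proof}
Let $n=|A|$ and $\|\delta f\|_\infty\le1$. We prove the bound for $xf$, with $x>0$.

For $t\ge1$, let $r=\lceil vt\rceil$ and $\ell=\lceil e^{\gamma t/(2d)}\rceil$, with $\gamma$ as in \eqref{erg}. Tile $\Zd$ by cubes of side $\ell$, placed so that at most $Cnr/\ell$ sites of $A$ lie outside the sets $Q_1$. In each cube, consider the evolution that uses only the noise of that cube. It agrees with the true one on $Q_1$ when $Q$ is sealed. Given two initial configurations, \eqref{erg} lets us couple the noises in $Q$ so that these evolutions agree on $Q_1$ at time $t$, except with probability $C\ell^de^{-\gamma t}$. We do this independently in all cubes. The two true processes then have at most $Cn(r/\ell+\ell^de^{-\gamma t})$ disagreements in $A$ on average. Using \eqref{fano} and decreasing $\gamma$, we get for all initial laws $\nu,\nu'$,
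\begin{equation}\label{dbar}
\osc S(t)f\le Cne^{-\gamma t},\qquad\big|\mathsf h(\nu S(t)|_A)-\mathsf h(\nu'S(t)|_A)\big|\le Cne^{-\gamma t},
\end{equation}
where $\osc$ denotes the supremum minus the infimum.

Let $t\ge2$. For $y\in\{-1,1\}^A$, apply the last statement of Lemma \ref{finite} to $g_y(\xi)=\pee(X^\xi_{t-1}|_A=y)$, and sum over $y$. Total variation is bounded by the Hellinger distance, so
\[
\sum_i\|\delta_{\si^i}S(t)-\delta_\si S(t)\|_A^2\le C\Big(\mathsf h\big(\delta_\si S(t)|_A\big)-\E\,\mathsf h\big(\delta_{X_1^\si}S(t-1)|_A\big)\Big)\le Cne^{-\gamma t}.
\]
With Lemma \ref{split} this gives
\begin{equation}\label{grad}
\|\Gamma S(t)f\|_\infty\le Cne^{-\gamma t},\qquad\|\delta S(t)f\|_\infty\le C(1+t)^d .
\end{equation}
For $t\le2$ these bounds follow directly from \eqref{speed}.

Now let $\Phi(s)=\log S(t-s)e^{xS(s)f}(\si)$. As long as $x\|\delta S(s)f\|_\infty\le1$, the inequality $e^z-1-z\le z^2$ for $|z|\le1$ gives
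\[
-\Phi'(s)\le bx^2\|\Gamma S(s)f\|_\infty .
\]
By \eqref{grad} there is $x_0>0$ such that, for $x\le x_0$, this holds up to time $s^*=\min(t,x^{-1/(2d)})$. Hence $\Phi(0)\le\Phi(s^*)+Cnx^2$. If $s^*=t$, then $\Phi(s^*)=xS(t)f(\si)$. Otherwise \eqref{dbar} gives
\[
\Phi(s^*)-xS(t)f(\si)\le x\osc S(s^*)f\le Cnx^2 .
\]
For $x>x_0$ the trivial bound $xn\le x^2n/x_0$ suffices. Letting $t\to\infty$ gives the statement for the stationary measure.
\end{proof}

\begin{remark}
Apply Theorem \ref{hamming} to sums of translates of a local function. It shows that in the steady state $\mu$ of any exponentially ergodic dynamics, deviations of empirical averages have probability exponentially small in the volume. By the entropy inequality, every other translation-invariant measure has strictly positive lower relative entropy density with respect to $\mu$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bccpsv} A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. \v Stefankovi\v c, E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. \emph{Electron. J. Probab.} 27 (2022).

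\bibitem{cms} P. Caputo, F. M\"unch, J. Salez. Entropy and curvature: beyond the Peres--Tetali conjecture. arXiv:2401.17148.

\bibitem{ccr} J.-R. Chazottes, P. Collet, F. Redig. Evolution of concentration under lattice spin-flip dynamics. \emph{J. Stat. Phys.} 184 (2021).

\bibitem{cgt} J.-R. Chazottes, S. Gallo, D. Takahashi. Finitary coding and Gaussian concentration for random fields. arXiv:2602.14618.

\bibitem{cdr} N. Crawford, W. De Roeck. Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-equilibrium perturbations. arXiv:1612.02620.

\bibitem{dlm} P. Del Moral, M. Ledoux, L. Miclo. On contraction properties of Markov kernels. \emph{Probab. Theory Related Fields} 126 (2003).

\bibitem{dgw} H. Djellout, A. Guillin, L. Wu. Transportation cost-information inequalities and applications to random dynamical systems and diffusions. \emph{Ann. Probab.} 32 (2004).

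\bibitem{gross} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975).

\bibitem{kuelske} C. K\"ulske. Concentration inequalities for functions of Gibbs fields with application to diffraction and random Gibbs measures. \emph{Comm. Math. Phys.} 239 (2003).

\bibitem{lehec} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013).

\bibitem{ligg} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{liu} K. Liu. From coupling to spectral independence and blackbox comparison with the down-up walk. \emph{Proc. APPROX/RANDOM}, 2021.

\bibitem{ls} E. Lubetzky, A. Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{mn} C. Maes, K. Neto\v cn\'y. Spacetime expansions for weakly interacting particle systems. \emph{J. Phys. A} 35 (2002).

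\bibitem{mo} F. Martinelli, E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region I. The attractive case. \emph{Comm. Math. Phys.} 161 (1994).

\bibitem{mw} P. Monmarch\'e, S. Wang. Logarithmic Sobolev inequalities for non-equilibrium steady states. arXiv:2309.07858.

\bibitem{stable} J. A. Monta\~n\`a-L\'opez, B. Roos, S. Stengele, \'A. Capel, R. Trivedi. Is rapid mixing stable? arXiv:2609.36016.

\bibitem{munch} F. M\"unch. Ollivier curvature, isoperimetry, concentration, and log-Sobolev inequality. arXiv:2309.06493.

\bibitem{ott} S. Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{pw} Y. Polyanskiy, Y. Wu. Strong data-processing inequalities for channels and Bayesian networks. In \emph{Convexity and Concentration}, Springer, 2017.

\bibitem{sz92} D. W. Stroock, B. Zegarlinski. The equivalence of the logarithmic Sobolev inequality and the Dobrushin--Shlosman mixing condition. \emph{Comm. Math. Phys.} 144 (1992).

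\bibitem{sz95} D. W. Stroock, B. Zegarlinski. On the ergodic properties of Glauber dynamics. \emph{J. Stat. Phys.} 81 (1995).

\end{thebibliography}

\end{document}
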